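\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,stmaryrd}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fb}{\overline{\mathbf{F}}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\eb}{\overline{\epsilon}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\rt}{\widetilde{\rho}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}

\begin{document}

\title{Explicit Serre weights in higher dimension and their complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

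\begin{abstract}
For two-dimensional mod $p$ Galois representations, the extension classes with a given Serre weight form an explicit linear subspace. We prove explicit criteria for the modularity of two families of Serre weights in higher dimension, for wildly ramified representations with repeated characters. One of them allows a ramified base. We deduce that the analogue of the linear subspace can be the cone over an arbitrary projective variety. Already in dimension $14$, for any fixed prime $p\ge17$, curves of every genus occur, and deciding whether a given weight is modular is NP-hard.
\end{abstract}

\maketitle

\section{Introduction}
Let $K/\Qp$ be a finite extension with residue field $k$, and let $\rho\colon G_K\to\GL_n(\Fb)$ be continuous. The weight part of Serre's conjecture asks for the set $W(\rho)$ of irreducible representations of $\GL_n(k)$ in which an automorphic globalisation of $\rho$ is modular (see Defn.~\ref{defn:W}). Given a representation $A$ of dimension $n-1$, a character $\chi$ and a Serre weight $\sigma$, consider the \emph{distinguished subset}
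\[
L_\sigma(A,\chi):=\{c\in H^1(G_K,A\otimes\chi^{-1})\mid \sigma\in W(\rho_c)\},
\]
where $\rho_c$ is the extension of $\chi$ by $A$ with class $c$. For $n=2$ this set is empty or a linear subspace. By \cite{ddr16,cegm17} for unramified $K$, and by Steinmetz \cite{ste22} for all $K$, the subspace is spanned by an explicit part of a basis coming from the Artin--Hasse exponential. To test a weight one checks that certain coordinates of $c$ vanish.

The basic question is whether there is such a recipe for $\GL_n$. Gee, Herzig and Savitt thought it unlikely \cite[\S1.6]{ghs18}. We prove two precise negative answers, both for fixed $n$ and fixed $p$. For a closed subset $X\subseteq(\PP^1)^r$ over $\Fb$, let
\[
\widehat X:=\bigcup_{(\ell_1,\dots,\ell_r)\in X}\ell_1\times\dots\times\ell_r\subseteq(\Fb^2)^r.
\]

\begin{thmx}\label{thm:A}
Let $r\ge2$, let $p\ge2r+11$ be prime and let $X\subseteq(\PP^1)^r$ be any closed subset. There exist an unramified $K/\Qp$, a representation $A$ of $G_K$ of dimension $2r+9$, a character $\chi$, a Serre weight $\sigma$ and a linear surjection $\mathrm{pr}\colon H^1(G_K,A\otimes\chi^{-1})\to(\Fb^2)^r$ such that
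\[
L_\sigma(A,\chi)=\mathrm{pr}^{-1}(\widehat X).
\]
\end{thmx}

Take $r=2$, so that $n=14$. For every irreducible curve over $\Fb$, some distinguished subset is then birational to the product of this curve with an affine space. In particular, distinguished subsets need not be finite unions of linear spaces in any algebraic coordinates.

\begin{thmx}\label{thm:B}
Fix a prime $p\ge17$. The following problem is NP-hard: given $f\ge1$, a representation $\rho\colon G_{\mathbf{Q}_{p^f}}\to\GL_{14}(\F_p)$ and a Serre weight $\sigma$, decide whether $\sigma\in W(\rho)$. So is deciding whether $\rho$ has a crystalline lift with given regular Hodge--Tate weights.
\end{thmx}

Here $\rho$ is specified by $f$ matrices over $\F_p$ as in \S\ref{subsec:coord}, and $\sigma$ by its highest weight. If the dimension may grow, we can also treat a ramified base.

\begin{thmx}\label{thm:C}
For $r,D\ge1$ there is an explicit $n_0=n_0(r,D)$ with the following property. Let $K/\Qp$ have ramification index $e$, with $p>en_0^2$. Let $X\subseteq\PP^r$ be a non-empty closed subset cut out by forms of degree $D$. Then there are $A,\chi,\sigma$, with $n\le n_0$, such that $L_\sigma(A,\chi)$ is the affine cone over the Segre embedding of $X\times\PP^{[K:\Qp]-1}$.
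\end{thmx}

These statements are deduced from two explicit recipes, Theorems \ref{thm:chain} and \ref{thm:flag}. Each gives a necessary and sufficient condition for the modularity of a weight, and neither condition mentions $p$-adic Hodge theory. The first asks for a cyclic chain of subspaces stable under the matrices defining $\rho$. The second asks for a composition series of $\rho$ in a prescribed order.

We do not determine the whole of $W(\rho)$. Our constructions depend on $\rho$ having repeated characters, so they say nothing about generic $\rho$. We make no claim that $14$ is optimal.

\subsection{Brief history and outline of the paper}
The two-dimensional conjecture was formulated in \cite{bdj10}, and its proof for $p>2$, under the Taylor--Wiles hypothesis, was completed in \cite{gls15}. In higher dimension, Gee and Geraghty \cite{gg12} related weights of ordinary forms to ordinary lifts. Le, Le Hung, Levin and Morra studied generic representations through local models \cite{llhlm23} and proved the modularity of their extremal weights \cite{llhlm22}. Bartlett, Le Hung and Levin \cite{blhl26} proved an inexplicit form of the conjecture for $n=3$.

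The work closest to ours is \cite{llhmpq}. It shows that the extremal weights of generic Fontaine--Laffaille representations cut out translated Schubert varieties. Intersections of many of these become complicated as $n$ grows, but each single weight there is decided by rank conditions. Our theorems concern a single weight, and in Theorems \ref{thm:A} and \ref{thm:B} the dimension does not depend on the complexity of the equations.

In \S\ref{sec:back} we recall the global input. In \S\ref{sec:coord} we put coordinates on spaces of extensions using Wach modules. Lemma \ref{lem:wach}(2) is a version for Wach modules of the congruence between inertial and Hodge--Tate weights due to Gee and Kisin; see \cite{bgk26}. In \S\ref{sec:unram} we prove the first recipe. The lifting of Wach modules there is in the spirit of \cite{blz04}, and Lemma \ref{lem:isotypic} is close to results of Bartlett \cite{bar20} for Hodge--Tate weights in $[0,p]$. The dimension count which follows it goes back to \cite{bdj10,gls15}. In \S\ref{sec:ram} we prove the second recipe, whose existence half follows \cite{gg12}. In \S\ref{sec:app} we deduce the three theorems. We use von Staudt's encoding of arithmetic by incidences, Plaisted's encoding of satisfiability by roots of unity \cite{pla84}, and Reineke's realisation of projective varieties as quiver Grassmannians \cite{rei13}.

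\section{Background and notation}\label{sec:back}
We assume throughout that $n\ge2$ and $p\nmid2n$. A \textbf{Serre weight} is an irreducible $\Fb$-representation of $\GL_n(k)$.

We use the global setting of \cite{blgg18} and \cite[\S5]{eg14}. Let $F/F^+$ be a CM extension which is unramified at all finite places and split above $p$, with $4\mid[F^+:\mathbf{Q}]$. Choose a place $\tilde v$ of $F$ over each $v\mid p$. Let $G/F^+$ be the definite unitary group of rank $n$ which is quasi-split at all finite places. Levels $U$ are sufficiently small, and hyperspecial above $p$ and at inert places. Write $S(U,\Lambda)$ for the algebraic automorphic forms with coefficients in a representation $\Lambda$ of $U_p$; this is exact in $\Lambda$. An irreducible $\bar r\colon G_F\to\GL_n(\Fb)$ with Hecke ideal $\mathfrak m$ is \textbf{modular of weight} $\otimes_v\sigma_v$ if $S(U,\otimes_v\sigma_v)_{\mathfrak m}\ne0$ for some $U$. The Galois representations $r_\pi$ are normalised to be dual to those of \cite{blggt14}, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $1$.

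\begin{defn}\label{defn:W}
A \textbf{globalisation} of $\rho$ is a pair $(F,\bar r)$ as above such that:
\begin{itemize}
\item for all $v\mid p$ we have $F_{\tilde v}\cong K$, and $\bar r|_{G_{F_{\tilde v}}}$ is an unramified twist of $\rho$;
\item $\zeta_p\notin F$, the group $\bar r(G_{F(\zeta_p)})$ is adequate, and $\bar r$ ramifies only at split places;
\item $\bar r$ has a conjugate self-dual automorphic lift which is potentially diagonalisable above $p$.
\end{itemize}
We write $\sigma\in W(\rho)$ if every globalisation of $\rho$ is modular of weight $\otimes_v\sigma$.
\end{defn}

Every $\rho$ in this paper is upper triangular, with diagonal characters satisfying $\psi_i/\psi_{i'}\ne\eb$ for $i<i'$. It therefore has an ordinary crystalline lift of regular weight \cite[Lem.~3.1.5]{gg12}, and hence a globalisation \cite[Lem.~A.5, Cor.~A.7]{eg14}. For all the weights we consider, we will show that `every' in the definition may be replaced by `some'.

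We use two kinds of characteristic zero coefficients $\Lambda$ for $\GL_n(\cO_K)$.
\begin{enumerate}
\item[(a)] $K$ is unramified and $\Lambda$ is algebraic of highest weight $(\lambda_{j,i})$. A lift has \textbf{type} $\Lambda$ if it is crystalline with Hodge--Tate weights $\{\lambda_{j,i}+n-i\}_i$ at the $j$th embedding.
\item[(b)] $\Lambda=\Ind_{B(k)}^{\GL_n(k)}(\tilde\theta_1\otimes\dots\otimes\tilde\theta_n)$ for distinct characters $\tilde\theta_i$ of $k^\times$. A lift has \textbf{type} $\Lambda$ if it is potentially crystalline of inertial type $\oplus_i\tilde\theta_i$, with weights $\{0,\dots,n-1\}$ at every embedding.
\end{enumerate}

\begin{thm}\label{thm:global}
Let $(F,\bar r)$ be a globalisation of $\rho$.
\begin{enumerate}
\item Some Jordan--H\"older factor of the reduction of $\otimes_v\Lambda_v$ is a modular weight of $\bar r$ if and only if an automorphic representation $\pi$ contributes to some $S(U,\otimes_v\Lambda_v)_{\mathfrak m}$. In that case $r_\pi|_{G_{F_{\tilde v}}}$ is, up to unramified twist, a lift of $\rho$ of type $\Lambda_v$.
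\item If $\rho$ has an upper triangular lift of type $\Lambda$, then such a $\pi$ exists for $\otimes_v\Lambda$.
\end{enumerate}
\end{thm}
\begin{proof}
The first part is exactness together with local-global compatibility at $p$ \cite{car14}. An upper triangular potentially crystalline representation is potentially diagonalisable \cite[Lem.~1.4.3]{blggt14}. So the second part follows from \cite[Thm.~A.4.1]{blgg13} and descent to $G$, as in \cite{blgg18}.
\end{proof}

\subsection{Notation}
Let $e$ and $f$ be the ramification index and residue degree of $K$, and put $q=p^f$. Embeddings $k\to\Fb$ are indexed by $j\in\mathbf{Z}/f\mathbf{Z}$ so that the fundamental characters satisfy $\omega_{j+1}^p=\omega_j$. Characters of $k^\times$ are viewed as characters of $I_K$ by class field theory, and $\tilde\theta$ is the Teichm\"uller lift of $\theta$. The upper triangular Borel subgroup is $B=TN$, with opposite $\overline B=T\overline N$. We let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Qp$, with uniformiser $\varpi$ and residue field $\F$.

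For multisets of $n$ integers, $H'\preceq H$ means that for each $d$ the sum of the $d$ largest elements of $H'$ is at most that of $H$, with equality for $d=n$.

\section{Explicit coordinates on spaces of extensions}\label{sec:coord}
In this section and the next, $K$ is unramified.

\subsection{Wach modules}
Write $\mathrm{Gal}(K(\mu_{p^\infty})/K)=\F_p^\times\times\gamma^{\Zp}$. In $\Zp\llbracket Z\rrbracket$, with its usual Frobenius and Galois action, put
\[
E=\sum_{x\in\F_p}(1+Z)^{[x]},\qquad u=E-p.
\]
The ring of $\F_p^\times$-invariants is $\Zp\llbracket u\rrbracket$. We have $u\equiv Z^{p-1}$ modulo $(p,Z^p)$, and $E$ is a unit multiple of $\varphi(Z)/Z$. Both $\varphi(u)$ and $\gamma(u)-u$ vanish at $u=0$ and at $u=-p$, so they are divisible by $uE$. Write $\gamma(u)=u+\kappa uE$. Then $1+p\kappa(0)=\epsilon(\gamma)^{p-1}$, so $\kappa$ is a unit.

A \textbf{Wach module} over $R\in\{\cO,\F\}$ is a product $M=\prod_jM_j$ of finite free $R\llbracket u\rrbracket$-modules, with isomorphisms $\varphi^*M_j[1/E]\cong M_{j+1}[1/E]$ and a compatible semilinear action of $\gamma$ which is trivial modulo $u$. We regard $\varphi^*M_j$ as a lattice in $M_{j+1}[1/E]$.

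After taking $\F_p^\times$-invariants, Berger's theorem \cite[\S III.4]{ber04} reads as follows. There is an equivalence $\rt\mapsto M(\rt)$ between lattices in crystalline representations and Wach modules over $\cO$. The reduction $\Mb(\rt)$ is a lattice in the invariants of the $(\varphi,\Gamma)$-module of $\rt\bmod\varpi$. After localising at $(E)$, the elementary divisors of $\varphi^*M_j$ relative to $M_{j+1}$ are the $E^{-h}$ for $h\in\mathrm{HT}_j(\rt)$.

The operator $\Theta=(\gamma-1)/\kappa u$ preserves any Wach module. Over $\F$ it satisfies
\begin{equation}\label{eq:leibniz}
\Theta(ux)\equiv u(\Theta+1)x\pmod{u^2M}\qquad(x\in M).
\end{equation}

\begin{lem}\label{lem:wach}
Let $M=M(\rt)$ and $H=\mathrm{HT}_j(\rt)$.
\begin{enumerate}
\item If $s$ is the sum of the $d$ largest elements of $H$, then $\varphi(\wedge^d\Mb_j)\subseteq u^{-s}\wedge^d\Mb_{j+1}$. Moreover $\Mb_{j+1}\subseteq u^{\min H}\varphi^*\Mb_j$.
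\item The eigenvalues of $\Theta$ on $\Mb_{j+1}/u$, with multiplicity, are the elements of $H$ modulo $p$.
\end{enumerate}
\end{lem}
\begin{proof}
The inclusions in (1) hold over $\cO$ with $E$ in place of $u$, and we reduce them.

For (2), note that $\Theta$ acts $\cO$-linearly on $M_{j+1}/E$. Localise at $(E)$ and filter this module by the images of $M_{j+1}\cap E^h\varphi^*M_j$. The dimension of the $h$th graded piece is the multiplicity of $h$ in $H$, and this piece is a subquotient of $E^h\varphi^*M_j/E^{h+1}\varphi^*M_j$. Since $E\mid\varphi(u)$, the action of $\gamma$ on $\varphi^*M_j/E$ is trivial. So $\gamma$ acts on the $h$th piece by $w^h$, where $w\in1+p\Zp^\times$ is the value of $\gamma(E)/E=1+\kappa u$ at $u=-p$. Hence $\Theta$ acts by $(w^h-1)/(w-1)\equiv h\pmod p$.
\end{proof}

\subsection{Constructing the representations}\label{subsec:coord}
Fix integers
\[
p-3\ge a_1>a_2>\dots>a_m\ge0,\qquad a_t-a_{t+1}\ge2,
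\]
and a graded $\F$-vector space $V=V_1\oplus\dots\oplus V_m$ of dimension $n$. Let $a$ be the endomorphism acting on $V_t$ by $a_t$, and define $u^{-a}$ accordingly. Put $V_{<t}=\oplus_{s<t}V_s$. Let $C=(C_j)_j$ be endomorphisms of $V$ with $C_j(V_t)\subseteq V_{<t}$. Define
\[
M^0_j=V\llbracket u\rrbracket,\qquad \varphi\colon M^0_j\to M^0_{j+1}[1/u]\ \text{ with matrix }\ P_j=u^{-a}(1+C_j).
\]
An action of $\gamma$ is given by matrices $G_j\equiv1\bmod u$ with
\[
G_{j+1}=P_j\varphi(G_j)P_j^{-1}(\gamma(u)/u)^a.
\]
The right-hand side turns congruences modulo $u^i$ into congruences modulo $u^{pi-p+3}$. So there is a unique solution. It is block upper triangular with scalar diagonal blocks, and $G_j\equiv1+\kappa ua\bmod u^2$. Thus $M^0$ is a Wach module, and
\begin{equation}\label{eq:residue}
\Theta\text{ acts on }M^0_j/u=V\text{ as }a.
\end{equation}
We write $\rho_C$ for the representation of $G_K$ attached to $M^0[1/u]$. It is filtered, with graded pieces $V_1\otimes\eb^{a_1},\dots,V_m\otimes\eb^{a_m}$.

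\begin{lem}\label{lem:coord}
Fix the restriction of $C$ to $V_{<m}$, and let $A$ be the corresponding representation. Sending $c=(C_j|_{V_m})_j$ to the class of $\rho_C$ is a linear isomorphism
\[
\Hom(V_m,V_{<m})^f\xrightarrow{\ \sim\ }\mathrm{Ext}^1_{G_K}(V_m\otimes\eb^{a_m},A).
\]
\end{lem}
\begin{proof}
Linearity follows from the uniqueness of the $G_j$. For $t<m$ we have $2\le a_t-a_m\le p-3$. So the relevant $H^0$ and $H^2$ vanish, and the two sides have the same dimension.

If the class of $c$ is zero, there are $x_j\in\Hom(V_m,V_{<m})((u))$ with
\[
c_j+(1+C_j)\varphi(x_j)=u^{a-a_m}x_{j+1}.
\]
Comparing the largest pole orders shows that the $x_j$ are integral. The left side is a series in $u^p$ and the right side is divisible by $u$, so both are divisible by $u^p$. Hence $u\mid x_{j+1}$ for all $j$, and then $c_j=0$.
\end{proof}

\section{Explicit Serre weights over unramified bases}\label{sec:unram}

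\subsection{The recipe}
Let $d=(d_{j,t})$ be integers with $0\le d_{j,t}\le\dim V_t$, and write $x^+=\max(x,0)$. Let $H_j$ be the multiset which, for each $t$, contains the following elements.
\[
\begin{array}{c|c|c|c|c}
\text{element}&a_t+1&a_t&a_t-p+1&a_t-p\\ \hline
\text{multiplicity}&(d_{j,t}-d_{j+1,t})^+&\min(d_{j,t},d_{j+1,t})&\dim V_t-\max(d_{j,t},d_{j+1,t})&(d_{j+1,t}-d_{j,t})^+
\end{array}
\]
Exactly $d_{j,t}$ of the elements belonging to $t$ are non-negative, and $H_j\subseteq[-p,p-2]$.

\begin{defn}
We call $d$ \textbf{admissible} if, for every $j$, consecutive elements of $H_j$ differ by at least $1$ and at most $p$. In that case $\sigma_d$ is the Serre weight whose highest weight $\lambda$ satisfies $\{\lambda_{j,i}+n-i\}_i=H_j$.

A \textbf{$d$-chain} for $C$ is a family of graded subspaces $F_j=\oplus_tF_{j,t}$ of $V\otimes\Fb$, for $j\in\mathbf{Z}/f\mathbf{Z}$, such that for all $j$ and $t$:
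\begin{itemize}
\item $\dim F_{j,t}=d_{j,t}$ and $C_j(F_j)\subseteq F_j$;
\item one of $F_{j,t}$ and $F_{j+1,t}$ contains the other.
\end{itemize}
\end{defn}

\begin{thm}\label{thm:chain}
For admissible $d$ the following are equivalent.
\begin{enumerate}
\item $\sigma_d\in W(\rho_C)$.
\item Some globalisation of $\rho_C$ is modular of weight $\otimes_v\sigma_d$.
\item $\rho_C$ has a crystalline lift with Hodge--Tate weights $(H_j)_j$.
\item There is a $d$-chain for $C$.
\end{enumerate}
\end{thm}

For $V_1$ and $V_2$ of dimension one and $m=2$, condition (4) says that certain coordinates $C_j$ vanish. This is the familiar shape of the answer for $\GL_2$.

Given a chain $F$, defined over $\F$, let $M(F)_j=F_j+uM^0_j$. Since $C_j$ preserves $F_j$, we have
\[
\varphi^*M(F)_j=u^{-a}\big(F_j\llbracket u\rrbracket+u^pV\llbracket u\rrbracket\big).
\]
Choosing bases adapted to the nested pairs $F_{j,t},F_{j+1,t}$ shows that its elementary divisors relative to $M(F)_{j+1}$ are the $u^{-h}$ with $h\in H_j$.

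\subsection{From lifts to chains}

\begin{prop}\label{prop:elim}
Let $d$ be arbitrary. Let $\rt$ be a crystalline lift of $\rho_C$ whose weights satisfy $H'_j\preceq H_j$ and $H'_j\equiv H_j\pmod p$ as multisets, for all $j$. Then $\Mb(\rt)=M(F)$ for a $d$-chain $F$, and $H'_j=H_j$.
\end{prop}
\begin{proof}
Write $\Mb=\Mb(\rt)$. By construction and by Lemma \ref{lem:wach}(1),
\[
M^0\subseteq\varphi^*M^0\subseteq u^{3-p}M^0,\qquad \varphi^*\Mb\subseteq u^{2-p}\Mb,\qquad \Mb\subseteq u^{-p}\varphi^*\Mb.
\]
Let $x$ and $y$ be the least integers with $\Mb\subseteq u^{-x}M^0$ and $M^0\subseteq u^{-y}\Mb$. The corresponding integers for the Frobenius pullbacks are $px$ and $py$. The inclusions give $px\le x+p-2$ and $py\le y+2p-3$. Therefore $uM^0\subseteq\Mb\subseteq M^0$.

Put $F_j=\Mb_j/uM^0_j\subseteq V$. It is stable under $\Theta$, so it is graded by \eqref{eq:residue}. By \eqref{eq:leibniz}, the eigenvalues of $\Theta$ on $\Mb_j/u$ are $a_t$ with multiplicity $\dim F_{j,t}$ and $a_t+1$ with multiplicity $\dim V_t/F_{j,t}$. These $2m$ numbers are distinct modulo $p$. The class of $a_t$ occurs $d_{j,t}$ times in $H_{j-1}$, so Lemma \ref{lem:wach}(2) gives $\dim F_{j,t}=d_{j,t}$.

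Now fix $j$, and let $\xi$ generate the top exterior power of $F_j$. Decompose its image under $1+C_j$ as $\sum_b\xi_b$, where $b=(b_t)$ and $\xi_b\in\bigotimes_t\wedge^{b_t}V_t$. Then
\[
\varphi(\xi)=\sum_bu^{-\sum_tb_ta_t}\xi_b.
\]
The lattice $\Mb_{j+1}$ is graded. Relative to its exterior power, a non-zero $\xi_b$ has a pole of order at least $\sum_t(b_t-d_{j+1,t})^+$. Set
\[
s(b)=\sum_t\big(b_ta_t+(b_t-d_{j+1,t})^+\big),\qquad b^0=(d_{j,t})_t.
\]
Then $s(b^0)$ is the sum of the $\dim F_j$ largest elements of $H_j$. By Lemma \ref{lem:wach}(1), $\varphi(\xi)$ has a pole of order at most $s(b^0)$. So $\xi_b\ne0$ implies $s(b)\le s(b^0)$.

Any $b\ne b^0$ with $\xi_b\ne0$ arises from $b^0$ by moving units to smaller indices $t$. Each move raises $s$ by at least $2-1=1$. Thus there is no such $b$, and $C_j$ preserves $F_j$. Further, $\xi_{b^0}=\xi$ has a pole of order exactly $\sum_t(d_{j,t}-\dim(F_{j,t}\cap F_{j+1,t}))$. This is at most $\sum_t(d_{j,t}-d_{j+1,t})^+$, which forces every pair to be nested.

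So $F$ is a chain and $\Mb=M(F)$. Its elementary divisors are given by $H_j$, so Lemma \ref{lem:wach}(1) yields $H_j\preceq H'_j$.
\end{proof}

\subsection{From chains to lifts}
In this subsection we assume that no $H_j$ has a repeated element.

\begin{lem}\label{lem:isotypic}
If $m=1$, then for every $d$-chain $F$ there is an upper triangular crystalline lift $\rt$ of $V\otimes\eb^{a_1}$ with weights $(H_j)$ and $\Mb(\rt)=M(F)$.
\end{lem}
\begin{proof}
Call a Wach module with a full flag of Wach submodules \emph{adapted} if each $M_{j+1}$ has a basis $(e_i)$, compatible with the flag, such that $\varphi^*M_j$ has a basis of the form $(E^{-h_{j,i}}e_i)$.

Any full flag of $V$ makes $M(F)$ adapted, because two flags have a common adapted basis. The $i$th graded piece is $\prod_ju^{c_{j,i}}\F\llbracket u\rrbracket$ with $c_{j,i}\in\{0,1\}$, and
\[
h_{j,i}=a_1-pc_{j,i}+c_{j+1,i}.
\]
These numbers make up $H_j$. For $i\ne i'$ put $b_{j+1}=h_{j,i}-h_{j,i'}$. Since $a_1+1$ and $a_1-p$ do not both lie in $H_j$, we have $0<|b_j|\le p$. If $|b_j|=p$, then $c_{j,i}=c_{j,i'}$. Hence
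\begin{equation}\label{eq:b}
|b_j|=p\ \Longrightarrow\ |b_{j+1}|=1.
\end{equation}

We lift $M(F)$ to an adapted Wach module over $\cO$ with the same $h_{j,i}$, by induction on the rank. Berger's theorem then finishes the proof. In rank one, $\prod_j\omega_j^{h_j}=\eb^{a_1}$ on inertia. We take a crystalline lift of $\eb^{a_1}$ with weights $h_j$ and apply Proposition \ref{prop:elim}.

For the inductive step, let $M'$ lift the submodule of corank one and let $M''$ lift the quotient. Put $Q=\Hom(M'',M')$ and $Q^\varphi=\varphi^*Q\subseteq Q[1/E]$. Consider the $\cO$-linear map
\[
\partial\colon(Q+Q^\varphi)\oplus uQ\longrightarrow u(Q+EQ^\varphi),\qquad(y,g)\longmapsto(\gamma-1)y-(\varphi-1)g.
\]
It is well defined because $uE$ divides $\varphi(u)$ and $\gamma(u)-u$.

A pair in $\ker\partial$ defines an extension of $M''$ by $M'$, with a section $s$ satisfying $\varphi(s)=s+y$ and $\gamma(s)=s+g$. Write $y=y_1+y_2$ with $y_1\in Q$ and $y_2\in Q^\varphi$. Then $s+y_1=\varphi(s)-y_2$ splits both the module and its Frobenius pullback, so the extension is adapted. Conversely $M(F)$, being adapted, comes from a pair in the kernel of $\partial\bmod\varpi$.

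The source and target of $\partial$ are complete and $\cO$-flat, and their formation commutes with reduction by adaptedness. So it suffices to show that $\partial\bmod\varpi$ is surjective, since its kernel then lifts. The flag of $M'$ filters both sides, which reduces us to $Q$ of rank one.

Work modulo $\varpi$ and let $e_j$ generate $Q_j$. Then $Q_j^\varphi=u^{-b_j}Q_j$, and the $j$th component of the target is $u^{\min(1,2-b_j)}Q_j$. By Lemma \ref{lem:wach}(2),
\[
(\gamma-1)(u^ie_j)\equiv\kappa(i+b_j)u^{i+1}e_j\pmod{u^{i+2}Q_j}.
\]
As $|b_j|\le p$, the operator $\varphi$ is topologically nilpotent on $u^2Q$. So the image of $\partial$ contains $u^2Q$. Next use $y=u^ie_j$ for $\min(0,1-b_j)\le i\le0$. The coefficient $i+b_j$ is non-zero modulo $p$ unless $i=0$ and $|b_j|=p$. Hence the image contains the whole $j$th component when $|b_j|<p$, and the cokernel is spanned by the $ue_j$ with $|b_j|=p$. In the cokernel such an element equals $\varphi(ue_j)$. This lies in component $j+1$, so it vanishes by \eqref{eq:b}.
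\end{proof}

\begin{prop}\label{prop:lift}
For every $d$-chain $F$ for $C$, there is an upper triangular crystalline lift $\rt$ of $\rho_C$ with weights $(H_j)$ and $\Mb(\rt)=M(F)$.
\end{prop}
\begin{proof}
We use induction on $m$. Let $\widetilde A$ be the lift for $V_{<m}$, and let $\widetilde B$ be the lift for $V_m$ given by Lemma \ref{lem:isotypic}. In the coordinates of Lemma \ref{lem:coord}, let
\[
L=\{c\mid c_j(F_{j,m})\subseteq F_{j,<m}\text{ for all }j\},
\]
and let $L'$ be the space of reductions of crystalline extensions of $\widetilde B$ by $\widetilde A$. We claim that $L'=L$.

Let $\rt$ be such an extension. By Proposition \ref{prop:elim}, $\Mb(\rt)=M(F')$ for a $d$-chain $F'$ for its reduction. The maps $M(\widetilde A)\to M(\rt)\to M(\widetilde B)$ give $F_{j,<m}\subseteq F'_{j,<m}$ and $F'_{j,m}\subseteq F_{j,m}$. By dimensions $F'=F$, so $L'\subseteq L$.

The module $H^1(G_K,\Hom(\widetilde B,\widetilde A))$ is free, since the residual $H^0$ vanishes. The crystalline classes form a saturated submodule. By \cite[Cor.~3.8.4]{bk90}, its rank is the number of triples $(j,h,h')$ with $h\in\mathrm{HT}_j(\widetilde A)$, $h'\in\mathrm{HT}_j(\widetilde B)$ and $h>h'$. The inequality $h>h'$ fails exactly when $h<0\le h'$. Therefore
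\[
\dim L'=\sum_j\big(\dim V_m\dim V_{<m}-d_{j,m}\dim(V_{<m}/F_{j,<m})\big)=\dim L.
\]
This proves the claim. The class of $\rho_C$ lies in $L$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Globalisations exist, so (1) implies (2). Theorem \ref{thm:global}(1) shows that (2) implies (3), and Proposition \ref{prop:elim} shows that (3) implies (4).

Assume (4), and let $\bar r$ be a globalisation. Write $\Lambda(\lambda)$ for the algebraic representation of highest weight $\lambda$, and $L(\lambda)$ for the simple module of the algebraic group $\GL_n^f$ in characteristic $p$. By Proposition \ref{prop:lift} and Theorem \ref{thm:global}, some factor of the reduction of $\otimes_v\Lambda(\lambda)$ is modular. It occurs in $\otimes_vL(\lambda'_v)$, where each $L(\lambda'_v)$ is a composition factor of the reduction of $\Lambda(\lambda)$. So it also occurs in the reduction of $\otimes_v\Lambda(\lambda'_v)$, and $\rho_C$ has a lift of type $\Lambda(\lambda'_v)$.

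By the linkage principle \cite[II.6.13]{jan03}, the weights of this lift satisfy the hypotheses of Proposition \ref{prop:elim}. Hence $\lambda'_v=\lambda$ for all $v$. Since $L(\lambda)$ restricts to $\sigma_d$, we obtain (1).
\end{proof}

\section{Explicit Serre weights over ramified bases}\label{sec:ram}
Now let $K$ be arbitrary and put $\eta=e(n-1)/(p-1)$. A character of $G_K$ restricts on inertia to $\omega_j^{n_j}$ for some $n_j$. Write $|\cdot|_j$ for the distance from $n_j/(q-1)$ to the nearest integer.

\begin{defn}
A set $\Sigma$ of restrictions to $I_K$ of characters $G_K\to\Fb^\times$ is \textbf{separated} if $\eta<1$ and $|\chi/\chi'|_j>\eta$ for all $j$ and all distinct $\chi,\chi'\in\Sigma$.
\end{defn}

For $\chi,\chi'$ in a separated set and an integer $\alpha$ we then have
\begin{equation}\label{eq:sep}
\chi/\chi'=\omega_j^\alpha\ \text{ and }\ |\alpha|\le(q-1)\eta\quad\Longrightarrow\quad\alpha=0.
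\end{equation}
On inertia $\eb=\omega_j^{e(q-1)/(p-1)}$. So $\chi/\chi'=\eb^i$ with $|i|<n$ forces $i=0$.

Fix a sequence $\underline\chi=(\chi_1,\dots,\chi_n)$ in a separated set $\Sigma$, with repetitions allowed. The characters $\theta_i=\chi_i\eb^{i-n}$ are distinct. Hence there is a unique Serre weight $\sigma_{\underline\chi}$ on whose $N(k)$-invariants $T(k)$ acts by $\otimes_i\theta_i$. It is a factor of the reduction of $\Lambda=\Ind_{B(k)}^{\GL_n(k)}\otimes_i\tilde\theta_i$.

\begin{thm}\label{thm:flag}
Suppose that the Jordan--H\"older factors of $\rho$ are characters whose restrictions to $I_K$ lie in $\Sigma$. The following are equivalent.
\begin{enumerate}
\item $\sigma_{\underline\chi}\in W(\rho)$.
\item Some globalisation of $\rho$ is modular of weight $\otimes_v\sigma_{\underline\chi}$.
\item There are subrepresentations $0=\rho_0\subset\rho_1\subset\dots\subset\rho_n=\rho$ with $(\rho_i/\rho_{i-1})|_{I_K}=\chi_i$.
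\end{enumerate}
\end{thm}

The main step is to show that all lifts of type $\Lambda$ are ordinary.

\begin{prop}\label{prop:ord}
Every lift $\rt$ of type $\Lambda$ of such a $\rho$ is upper triangular, with $i$th diagonal character equal to $\tilde\theta_i\epsilon^{n-i}$ on inertia.
\end{prop}
\begin{proof}
Let $K'=K(\pi_K^{1/(q-1)})$ for a uniformiser $\pi_K$, and let $\Delta=\mathrm{Gal}(K'/K)$. Let $\mathfrak M$ be the contravariant Kisin module of $\rt|_{G_{K'}}$, with its descent data \cite{kis06}, \cite[\S5]{cl18}. In this proof $u$ denotes its variable. The module has height at most $n-1$, and $\mathfrak M/u$ is a lattice, stable under $\varphi$ and $\Delta$, in $D=D_{\mathrm{cris}}(\rt^\vee|_{G_{K'}})$.

A composition series of $\rho$ filters $\mathfrak M/\varpi$ by rank one modules with descent data. Each has a basis $(e_j)$ such that $\Delta$ acts on $e_j$ by some $\theta_{i(j)}^{-1}$, and
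\[
\varphi(e_{j-1})=(\text{unit})\,u^{r_j}e_j,\qquad0\le r_j\le e(q-1)(n-1).
\]
Define $\alpha_j$ by $p\alpha_{j-1}=r_j+\alpha_j$. These numbers are integers, because $\varphi$ commutes with $\Delta$. They lie in $[0,(q-1)\eta]$. The corresponding factor of $\rho$ is $\theta_{i(j)}\omega_j^{\alpha_j}$ on inertia, as one sees by solving $x_{j-1}^p=(\text{unit})\,u^{r_j}x_j$.

All the $\theta_i^{-1}$ occur in the $0$th component of $\mathfrak M/(\varpi,u)$, so some piece has $i(0)=n$. For this piece $\theta_n=\chi_n\in\Sigma$, and \eqref{eq:sep} gives $\alpha_0=0$. The recursion then forces all $r_j$ and $\alpha_j$ to vanish. So $\varphi$ is not nilpotent on $\mathfrak M/(\varpi,u)$, and the slope zero part of $D$ is non-zero.

The Hodge numbers of $D$ are non-negative. By weak admissibility, the slope zero part is a $\Delta$-stable weakly admissible subobject with all Hodge numbers zero. By regularity it has rank one. Thus $\rt$ has a quotient character which equals some $\tilde\theta_i$ on inertia. Its reduction $\chi_i\eb^{i-n}$ lies in $\Sigma$, so $i=n$.

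The kernel, twisted by $\epsilon^{-1}$, satisfies the hypotheses in dimension $n-1$ for the set $\Sigma\eb^{-1}$ and the sequence $(\chi_i\eb^{-1})_{i<n}$. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
As before (1) implies (2). Theorem \ref{thm:global}(1) and Proposition \ref{prop:ord} show that (2) implies (3).

Assume (3). Lift the $i$th graded piece to a character equal to $\tilde\theta_i\epsilon^{n-i}$ on inertia. No ratio of graded pieces is cyclotomic, so the obstructions in $H^2$ vanish and the successive extensions lift. The lift is potentially semistable by \cite[Lem.~3.1.4]{gg12}. It is potentially crystalline because the $\theta_i$ are distinct. For any globalisation, Theorem \ref{thm:global} now gives a $\pi$ of type $\otimes_v\Lambda$, and Proposition \ref{prop:ord} applies to $r_\pi$. It remains to identify the weight. We suppress the product over $v\mid p$.

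By local-global compatibility, $\pi_v$ is the normalised induction of $\delta_B^{1/2}\tilde\xi$. Here $\tilde\xi$ is a unit-valued character of $T(K)$ which restricts to $\tilde\theta_n^{-1}\otimes\dots\otimes\tilde\theta_1^{-1}$ on $T(\cO_K)$. Put $t=\mathrm{diag}(\pi_K^{n-1},\dots,\pi_K,1)$. Then $\pi_v$ contains a $\tilde\xi$-eigenvector for the Iwahori subgroup on which
\[
U_t=\sum_{\nu\in N(\cO_K)/tN(\cO_K)t^{-1}}\nu t
\]
acts by a unit. Scaling and reducing gives a non-zero mod $p$ form $\phi$, killed by $\mathfrak m$, with Iwahori character $\xi$ and $U_t\phi\in\Fb^\times\phi$.

Let $N_1=\ker(N(\cO_K)\to N(k))$ and $\phi'=\sum_{\nu\in N_1/tN(\cO_K)t^{-1}}\nu t\phi$. By the Iwahori decomposition, $\phi'$ is a $\xi$-eigenvector for the opposite Iwahori subgroup. It defines a map from $\Ind_{\overline B(k)}^{\GL_n(k)}\xi$ to the space of forms, which sends $w=\sum_{\nu\in N(k)}\nu\otimes1$ to $U_t\phi\ne0$.

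The weight $\sigma_{\underline\chi}^\vee$ has character $\xi$ on its $N(k)$-invariants, hence also on its $\overline N(k)$-coinvariants. So it embeds in this induction. As $\xi$ is regular, the Bruhat decomposition shows that $w$ spans the $\xi$-eigenspace of the $N(k)$-invariants. Thus $w\in\sigma_{\underline\chi}^\vee$. Therefore $\sigma_{\underline\chi}^\vee$ embeds in the forms killed by $\mathfrak m$, which proves (1).
\end{proof}

\begin{rem}
Linearity fails as early as $n=3$. Let $\chi_1$ and $\chi$ restrict to distinct members of a separated set. Take $A=\chi_1^{\oplus2}$ and $\underline\chi=(\chi_1,\chi,\chi_1)$. In the Artin--Hasse basis of \cite{ste22} a class is a $2\times ef$ matrix. By Theorem \ref{thm:flag}, it lies in $L_{\sigma_{\underline\chi}}(A,\chi)$ if and only if this matrix has rank at most one.
\end{rem}

\section{The distinguished subsets}\label{sec:app}

\subsection{Computing with chains}
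Let $r\ge2$ and $p\ge2r+11$. We apply \S\ref{sec:unram} with $m=r+5$, $a_t=2(m-t)$ and
\[
V_1=\dots=V_{r+3}=\F^2,\qquad V_{r+4}=\F^3,\qquad V_{r+5}=\F.
\]
So $n=2r+10$. We call $V_1,\dots,V_r$ the \textbf{input registers} and $V_{r+1},V_{r+2},V_{r+3}$ the \textbf{work registers}. A value of a register is a line in it. The line through $(1,z)$ is the finite value $z$.

An \textbf{instruction} consists of three distinct registers $x,y,z$ and an equation $z=\alpha x+\beta y+\delta$ or $z=xy$. To these equations we attach the following maps from $V_{r+4}$ to the sum of the three registers, respectively:
\begin{align*}
(w_0,w_1,w_2)&\mapsto\big((w_0,w_1),\ (w_0,w_2),\ (w_0,\alpha w_1+\beta w_2+\delta w_0)\big),\\
(w_0,w_1,w_2)&\mapsto\big((w_0,w_1),\ (w_1,w_2),\ (w_0,w_2)\big).
\end{align*}
Suppose that $x$ and $y$ are finite. The first two components then determine a unique line in $V_{r+4}$, and $w_0\ne0$ on it. Hence:
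\begin{itemize}
\item[($*$)] for finite $x$ and $y$, some line of $V_{r+4}$ maps into the sum of the three values if and only if $z$ is finite and the equation holds.
\end{itemize}
By composing with an element of $\GL_2$, we may read an input register in any projective coordinate. Each instruction is labelled either as a \emph{check} or, if $z$ is a work register, possibly as an \emph{assignment}.

A \textbf{test} consists of a coordinate $x_i$ on each input register, a polynomial $g$ in these coordinates, and a sequence of instructions. The sequence computes $g$ by assignments, reading only inputs and values it has already assigned. It then checks that the result equals $0x_1+0x_2+0$. Every polynomial has a test: keep a partial sum in one work register and a partial product in another, and write each new value to the third. Constants are assigned using $\alpha=\beta=0$.

\begin{lem}\label{lem:program}
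Suppose given tests with $T\ge1$ instructions in total, and let $f=2T+2$. There are $A,\chi,\sigma,\mathrm{pr}$ as in Theorem \ref{thm:A} and a closed subset $Y\subseteq(\PP^1)^r$ such that $L_\sigma(A,\chi)=\mathrm{pr}^{-1}(\widehat Y)$ and:
\begin{enumerate}
\item if a point of $Y$ is finite in the coordinates of a test, then the polynomial of that test vanishes at it;
\item if a point is finite in the coordinates of all tests and all their polynomials vanish at it, then it lies in $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
On $V_{<m}$ let $C_{2i}$ be the map attached to the $i$th instruction, for $1\le i\le T$, and let all other $C_j$ be zero. This defines $A$. Let $\chi=\eb^{a_m}$. Define $d$ as follows.
\begin{itemize}
\item For an input register, $d_{j,t}=1$ for all $j$.
\item For a work register, $d_{j,t}=2$ if $j=\pm1$, or if $j=2i-1$ and the $i$th instruction is an assignment to it. Otherwise $d_{j,t}=1$.
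\item $d_{j,r+4}$ is $1$ for even $j$ and $2$ for odd $j$.
\item $d_{0,m}=1$, and $d_{j,m}=0$ for $j\ne0$.
\end{itemize}
The table in \S\ref{sec:unram} shows that $H_j$ has no repeated element. It lies in $[-p,p-2]$ and contains both $a_1$ and $a_1-p+1$, so its gaps are less than $p$. Thus $d$ is admissible, and we put $\sigma=\sigma_d$.

Consider chains in $V_{<m}$. Such a chain gives each register a value at each even $j$. The nesting condition says that this value is unchanged from $j$ to $j+2$ if $d_{j+1,t}=1$, and is unconstrained if $d_{j+1,t}=2$. The lines in $V_{r+4}$ at different even $j$ are independent of each other, since any two lines lie in a plane. The only remaining condition is stability under the $C_{2i}$.

Let $Y$ be the set of input values of chains. It is closed, being the image of a projective variety. Properties (1) and (2) follow from ($*$) by induction along each test. There is no further condition on closing up the cycle, because the work registers are unconstrained at $j=\pm1$.

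By Lemma \ref{lem:coord} and Theorem \ref{thm:chain}, a class $c=(c_j)\in V_{<m}^f$ lies in $L_\sigma(A,\chi)$ if and only if $c_0\in F_0$ for some chain $F$ in $V_{<m}$. At $j=0$ the lines in the work registers and in $V_{r+4}$ can be changed arbitrarily without changing the inputs. So the condition is $\mathrm{pr}(c)\in\widehat Y$, where $\mathrm{pr}(c)$ is the component of $c_0$ in the input registers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose $r+1$ distinct points $\xi\in\PP^1$ such that no irreducible component of $X$ lies in any of the divisors $x_i=\xi$. The affine charts $(\PP^1\setminus\{\xi\})^r$ cover $(\PP^1)^r$, and their common intersection meets $X$ in a dense subset. Apply Lemma \ref{lem:program} to tests for generators of the ideal of $X$ in each chart. By (1) we have $Y\subseteq X$. By (2) the closed set $Y$ contains a dense subset of $X$. So $Y=X$.
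\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We reduce from 3-SAT, with three distinct variables in each clause. Let the formula have $s$ variables. Let $\ell_1,\dots,\ell_s$ be the first $s$ primes different from $p$, and let $R$ be their product. For $x\in\mu_R(\Fb)$ put
\[
b_i(x)=\ell_i^{-1}\sum_{h=0}^{\ell_i-1}x^{hR/\ell_i}.
\]
This is $1$ if $x^{R/\ell_i}=1$ and $0$ otherwise. By the Chinese remainder theorem, $(b_i(x))_i$ runs through all of $\{0,1\}^s$.

A clause in the variables $i,i',i''$ holds if and only if a product of three factors of the form $b$ or $1-b$ vanishes. This product is a polynomial over $\F_p$ in $y=x^{R/\ell_i\ell_{i'}\ell_{i''}}$, of degree at most $3\ell_i\ell_{i'}\ell_{i''}$. We compute $y$ by repeated squaring, copying a value before multiplying it by itself. We then evaluate the polynomial by Horner's rule. This uses three work registers and a number of instructions polynomial in $s$.

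Take $r=2$. In the coordinates $(x_1,x_2)$, test $x_1^R-1$ and the polynomial of each clause, evaluated at $x=x_1$. In the coordinates $(1/x_1,x_2)$, test $(1/x_1)^R-1$.

Suppose that $(x_1,0)\in Y$. The last test shows that $x_1\ne\infty$. The others then show that $x_1\in\mu_R$ and that it gives a satisfying assignment. Conversely, a satisfying assignment gives a point $(x_1,0)\in Y$ by Lemma \ref{lem:program}(2).

Let $c$ have $\mathrm{pr}(c)=((0,0),(1,0))$ and all other coordinates zero. Then $\sigma\in W(\rho_c)$ if and only if $Y$ contains a point with $x_2=0$, that is, if and only if the formula is satisfiable. The matrices of $\rho_c$ have entries in $\F_p$. They and $\sigma$ are written down in polynomial time. The assertion about crystalline lifts follows from Theorem \ref{thm:chain}.
\end{proof}

\subsection{Projective varieties over a ramified base}
\begin{proof}[Proof of Theorem \ref{thm:C}]
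Put $V=\Fb^{r+1}$. Let $P$ be the space of linear functionals on forms of degree $D$ which kill the equations of $X$. It is non-zero, because $X$ is non-empty. Let $\mu$ run through the $s=\binom{r+D-1}{r}$ monomials of degree $D-1$. Define $\iota_\mu\colon P\to V$ by $y(\iota_\mu(\phi))=\phi(\mu y)$ for all linear forms $y$. Put
\[
n=r+2+(s+1)\dim P\ \le\ n_0:=r+2+(s+1)\tbinom{r+D}{r}.
\]
Since $p>en^2$, the characters $(\prod_j\omega_j)^{ien}$ with $0\le i<n$ are distinct and form a separated set. As $s+3\le n$, we can choose characters $\chi$, $\chi_1$, $\chi_2$ and $\psi_\mu$ of $G_K$ restricting to distinct members of it.

Choose non-zero classes $c_{i\mu}\in H^1(G_K,\chi_i\psi_\mu^{-1})$ for $i=1,2$. Let $A$ be the extension
\[
0\to(V\otimes\chi_1)\oplus(P\otimes\chi_2)\to A\to\bigoplus_\mu P\otimes\psi_\mu\to0
\]
whose class has components $\iota_\mu\otimes c_{1\mu}$ and $\mathrm{id}\otimes c_{2\mu}$.

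A subrepresentation $A'\subseteq A$ containing each of the $s+2$ characters exactly once is given by a line in each multiplicity space, compatible with the maps $\iota_\mu$ and $\mathrm{id}$. This amounts to lines $\langle v\rangle\subseteq V$ and $\langle\phi\rangle\subseteq P$ with $\iota_\mu(\phi)\in\langle v\rangle$ for all $\mu$. The condition says that $\phi$ kills the degree $D$ part of the ideal of $[v]$. Equivalently, $\phi$ is proportional to evaluation at $v$. So such an $A'$ with given $v$ exists if and only if $[v]\in X$.

Let $\underline\chi$ begin with $\chi_1,\chi,\chi_2$ and one copy of each $\psi_\mu$. Let it continue with the remaining copies of $\chi_1$ and $\chi_2$, followed by the remaining copies of the $\psi_\mu$. Put $\sigma=\sigma_{\underline\chi}$ and $H=H^1(G_K,\chi_1\chi^{-1})$. Then $\dim H=[K:\Qp]$. Moreover $V\otimes H$ embeds in $H^1(G_K,A\otimes\chi^{-1})$, because $\chi$ is not a factor of $A$.

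Suppose that $\rho_c$ has a composition series of type $\underline\chi$. Its first step is a line $\langle v\rangle\subseteq V$, and its second step shows that $c\in v\otimes H$. Intersecting step $s+3$ with $A$ gives an $A'$ as above, so $[v]\in X$.

Conversely, let $[v]\in X$ and $c\in v\otimes H$. Then $\rho_c$ contains an extension of $\chi$ by $\langle v\rangle\otimes\chi_1$. Adding $A'$ to it, and then filtering $A/A'$, gives a series of type $\underline\chi$. By Theorem \ref{thm:flag},
\[
L_\sigma(A,\chi)=\{v\otimes h\mid[v]\in X,\ h\in H\}.\qedhere
\]
\end{proof}

\begin{thebibliography}{LLHMPQ}
\bibitem[Bar20]{bar20} R. Bartlett, \emph{Irreducible components of some moduli spaces of crystalline Galois representations}, Forum Math. Sigma 8 (2020).
\bibitem[BDJ10]{bdj10} K. Buzzard, F. Diamond, F. Jarvis, \emph{On Serre's conjecture for mod $\ell$ Galois representations over totally real fields}, Duke Math. J. 155 (2010).
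\bibitem[Ber04]{ber04} L. Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. 140 (2004).
\bibitem[BGK26]{bgk26} B. Bhatt, T. Gee, M. Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.
\bibitem[BK90]{bk90} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem[BLGG13]{blgg13} T. Barnet-Lamb, T. Gee, D. Geraghty, \emph{Serre weights for rank two unitary groups}, Math. Ann. 356 (2013).
\bibitem[BLGG18]{blgg18} T. Barnet-Lamb, T. Gee, D. Geraghty, \emph{Serre weights for $U(n)$}, J. Reine Angew. Math. 735 (2018).
\bibitem[BLGGT14]{blggt14} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BLHL26]{blhl26} R. Bartlett, B. V. Le Hung, B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A. Dotto, arXiv:2604.17466.
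\bibitem[BLZ04]{blz04} L. Berger, H. Li, H. J. Zhu, \emph{Construction of some families of 2-dimensional crystalline representations}, Math. Ann. 329 (2004).
\bibitem[Car14]{car14} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem[CEGM17]{cegm17} F. Calegari, M. Emerton, T. Gee, L. Mavrides, \emph{Explicit Serre weights for two-dimensional Galois representations}, Compos. Math. 153 (2017).
\bibitem[CL18]{cl18} A. Caraiani, B. Levin, \emph{Kisin modules with descent data and parahoric local models}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[DDR16]{ddr16} L. Demb\'el\'e, F. Diamond, D. Roberts, \emph{Serre weights and wild ramification in two-dimensional Galois representations}, Forum Math. Sigma 4 (2016).
\bibitem[EG14]{eg14} M. Emerton, T. Gee, \emph{A geometric perspective on the Breuil--M\'ezard conjecture}, J. Inst. Math. Jussieu 13 (2014).
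\bibitem[GG12]{gg12} T. Gee, D. Geraghty, \emph{Companion forms for unitary and symplectic groups}, Duke Math. J. 161 (2012).
\bibitem[GHS18]{ghs18} T. Gee, F. Herzig, D. Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).
\bibitem[GLS15]{gls15} T. Gee, T. Liu, D. Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015).
\bibitem[Jan03]{jan03} J. C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.
\bibitem[Kis06]{kis06} M. Kisin, \emph{Crystalline representations and $F$-crystals}, Algebraic geometry and number theory, Birkh\"auser, 2006.
\bibitem[LLHLM22]{llhlm22} D. Le, B. V. Le Hung, B. Levin, S. Morra, \emph{Extremal weights and a tameness criterion for mod $p$ Galois representations}, arXiv:2206.06442.
\bibitem[LLHLM23]{llhlm23} D. Le, B. V. Le Hung, B. Levin, S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).
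\bibitem[LLHMPQ]{llhmpq} D. Le, B. V. Le Hung, S. Morra, C. Park, Z. Qian, \emph{Moduli of Fontaine--Laffaille representations and a mod-$p$ local-global compatibility result}, arXiv:2109.02720.
\bibitem[Pla84]{pla84} D. A. Plaisted, \emph{New NP-hard and NP-complete polynomial and integer divisibility problems}, Theoret. Comput. Sci. 31 (1984).
\bibitem[Rei13]{rei13} M. Reineke, \emph{Every projective variety is a quiver Grassmannian}, Algebr. Represent. Theory 16 (2013).
\bibitem[Ste22]{ste22} M. F. A. Steinmetz, \emph{Explicit Serre weights for two-dimensional Galois representations over a ramified base}, arXiv:2002.06029.
\end{thebibliography}

\end{document}
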